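# Neumann and Dirichlet eigenvalues without convexity: $\mu_{k+2}\le\lambda_k$ and $\mu_{d+1}<\lambda_1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Payne (for $d=2$) and Levine and Weinberger proved that the Neumann and Dirichlet eigenvalues of a convex domain in $\mathbb R^d$ satisfy $\mu_{k+d}\le\lambda_k$. The same inequality has been conjectured for all bounded domains. We prove that $\mu_{k+2}\le\lambda_k$ for every $k$ and every bounded open set in every dimension $d\ge2$. This settles the conjecture in the plane, and it improves the index shift in the Friedlander–Filonov inequality in all these dimensions. We also prove $\mu_{d+1}<\lambda_1$, which settles the case $k=1$ in every dimension $d\ge 2$.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a nonempty bounded open set. Write
$$0<\lambda_1\le\lambda_2\le\cdots,\qquad 0=\mu_1\le\mu_2\le\cdots$$
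for the min–max values of $\int_\Omega|\nabla u|^2/\int_\Omega|u|^2$ on $H_0^1(\Omega)$ and $H^1(\Omega)$, respectively. The $\lambda_j$ are the Dirichlet eigenvalues. The $\mu_j$ are the Neumann eigenvalues whenever the Neumann spectrum is discrete, for example when $\Omega$ is Lipschitz.

**Conjecture** ([17, Conjecture 3.2.42]; see also [3, 5, 16]). Every bounded domain in $\mathbb R^d$ satisfies $\mu_{k+d}\le\lambda_k$ for all $k\ge1$.

### Previous results

* **Convex domains.** The inequality was proved by Payne [19] for $d=2$ and by Levine and Weinberger [16] for all $d$.
* **General domains, all $k$.** The best known inequality is $\mu_{k+1}<\lambda_k$, due to Friedlander [10] and Filonov [6]. Larger shifts are known for large $k$ under further hypotheses, with thresholds or constants depending on the domain; see [9].
* **Simply connected planar domains.** Rohleder [20] proved $\mu_{k+2}\le\lambda_k$ for simply connected Lipschitz domains, and recently made the inequality strict [21]. His argument uses the Hodge Laplacian on 1-forms (see also [11, 14]). In that argument each hole contributes a harmonic form and costs one index.
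* **The case $k=1$.** Tang and Zhang [22] settled $d=2$, $k=1$ for Lipschitz domains of any connectivity. Filonov proved $\mu_3<\lambda_1$ for $d\ge3$ [8]. He also obtained a shift of at least $C(e/2)^d$ for $k=1$ [7], which gives this case of the conjecture in sufficiently high dimension.

### New results

**Theorem A.** For every nonempty bounded open set $\Omega\subset\mathbb R^d$, $d\ge2$, and every $k\ge1$,
$$\mu_{k+2}\le\lambda_k .$$

**Theorem B.** For every nonempty bounded open set $\Omega\subset\mathbb R^d$, $d\ge2$,
$$\mu_{d+1}<\lambda_1 .$$

Theorem A proves the planar conjecture in full, with no assumption on topology or boundary regularity. For $d\ge3$ it is, to my knowledge, the first improvement of Friedlander's shift valid for all domains and all $k$. Theorem B proves the conjecture for $k=1$; in $\mathbb R^3$ it improves $\mu_3<\lambda_1$ to $\mu_4<\lambda_1$.

The shift in Theorem A is optimal for $d=2$, since a disk has $\mu_4>\lambda_1$. The shift in Theorem B is optimal for $d=2$ and for $d=3$, where a ball has $\mu_5>\lambda_1$. For $d\ge3$ and $k\ge2$, we obtain the shift $2$ and not the conjectured shift $d$.

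### Method

One motivation is the wave device in Hatcher's work on hot spots in constant curvature [12]. He applies Killing fields to eigenfunctions to construct test functions. He plays these against an eigenvalue inequality obtained by adjoining a wave $w$ with $|\nabla w|^2=\mu|w|^2$, and concludes by a deformation in the Klein model. The wave device goes back to [6, 18], and derivatives of Dirichlet eigenfunctions already appear in [16, 19].

We also adjoin a wave, and Hatcher's other two ingredients have loose analogues here. On a nonconvex domain, a Killing derivative of a Dirichlet eigenfunction produces a boundary curvature term of unknown sign. We avoid this term by composing the derivative with a Fourier multiplier of order $-1$. The resulting test spaces, each enlarged by a wave, are parametrized by the Klein ball $\{|\xi|<1\}$ in *frequency space*. They come in two orientations, and both degenerate to Filonov's test space at the ideal boundary. If Theorem A failed, comparing the two orientations would extend a map of degree $\pm2k$ over a ball. In odd dimensions we make one frequency coordinate complex.

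In the plane, the degree is just a winding number, and the algebraic identity used at the center of the ball is Rohleder's div–curl identity [20]. Choosing test functions by topology is in the tradition of Weinberger [23] and Hersch [13].

For Theorem B we apply all words in the Killing fields tangent to a hyperplane to one test function. The energies telescope, and the Borsuk–Ulam theorem finishes the proof.

### Notation

Put $D=-i\nabla$ and
$$Q(\psi)=\int_\Omega\bigl(|\nabla\psi|^2-|\psi|^2\bigr).$$
For vector-valued $\psi$, $Q$ is summed over the components. Functions are complex-valued in Sections 2–4 and real-valued in Section 5. Elements of $H_0^1(\Omega)$ are extended by zero.

The Fourier transform is unitary, so
$$Q(u)=\int_{\mathbb R^d}(|\xi|^2-1)|\hat u|^2\,d\xi\qquad(u\in H_0^1(\Omega)).\tag{1}$$
The product $z\cdot w=\sum_j z_jw_j$ on $\mathbb C^d$ is bilinear, and $|z|$ is the Hermitian norm.

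## 2. An energy inequality

For $a\in\mathbb C^d$ with $|a|\le1$, put $b=1-|a|^2$ and
$$\alpha_a(\zeta)=1-\bar a\cdot\zeta,\qquad R_a(\zeta)=b|\zeta-a|^2+|\bar a\cdot(\zeta-a)|^2,\qquad h_a(x)=e^{i\bar a\cdot x}.$$
Expanding the squares gives
$$R_a(\zeta)-|\alpha_a(\zeta)|^2=b\,(|\zeta|^2-1)\qquad(\zeta\in\mathbb C^d).\tag{2}$$
For real $a$ with $|a|<1$, this is the identity behind the isometry of the Klein ball that moves $a$ to $0$. For real $\xi$ we have
$$R_{\bar a}(\xi)=R_a(\xi),\qquad \alpha_{\bar a}(\xi)=\overline{\alpha_a(\xi)},\qquad b|\xi-a|^2\le R_a(\xi)\le|\xi-a|^2.\tag{3}$$

**Lemma 1.** Let $|a|<1$, let $u_1,\dots,u_d\in H_0^1(\Omega)$, and put $f=\sum_j(D_j-a_j)u_j$. Define $v$ by $\hat v=\alpha_a\hat f/R_a$. Then $v|_\Omega\in H^1(\Omega)$, and for every $c\in\mathbb C$,
$$Q(v+ch_a)\le\int_{\mathbb R^d}\frac{|\xi|^2-1}{R_a(\xi)}\,|\hat f(\xi)|^2\,d\xi .$$

*Proof.* Write $U=(u_1,\dots,u_d)$. The function $\hat U$ is bounded, and $(1+|\xi|)\hat U\in L^2$. Since $|\hat f|\le|\xi-a||\hat U|$, (3) gives
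$$|\hat v(\xi)|\le\frac{(1+|\xi|)\,|\hat U(\xi)|}{b\,|\xi-a|}.$$
Because $d\ge2$, $\hat v$ is integrable on $\{|\xi|<2\}$. Also $(1+|\xi|)\hat v$ is square integrable on $\{|\xi|\ge2\}$. Thus $v$ is the sum of a smooth function, bounded together with its derivatives, and a function in $H^1(\mathbb R^d)$. In particular $v|_\Omega\in H^1(\Omega)$. Since $|\xi-\bar a|=|\xi-a|$, the same bound shows that $(D-\bar a)v\in L^2(\mathbb R^d)^d$.

Put $\psi=v+ch_a$ and
$$Y=(D-\bar a)\psi=(D-\bar a)v,\qquad Z=(1-a\cdot D)\psi=(1-a\cdot D)v+cb\,h_a .$$
Apply (2), with $\bar a$ in place of $a$, to $\zeta=D\psi/\psi$ and multiply by $|\psi|^2$. This gives the pointwise identity
$$b\bigl(|\nabla\psi|^2-|\psi|^2\bigr)=b|Y|^2+|a\cdot Y|^2-|Z|^2,\tag{4}$$
which is immediate where $\psi=0$.

Set $A=\int|\alpha_a|^2|\hat f|^2/R_a\,d\xi$. Enlarging the region of integration to $\mathbb R^d$ and using Plancherel's theorem, we get
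$$\int_\Omega\bigl(b|Y|^2+|a\cdot Y|^2\bigr)\le\int R_{\bar a}|\hat v|^2\,d\xi=A.\tag{5}$$

Next, $f\in L^1\cap L^2$ vanishes a.e. outside $\Omega$, and
$$\int f\,\overline{h_a}=\sum_j\int D_j\bigl(e^{-ia\cdot x}u_j\bigr)=0 .$$
Parseval's formula, applied to each of the two parts of $v$, therefore gives
$$\int_\Omega Z\bar f=\int\overline{\alpha_a}\,\hat v\,\overline{\hat f}\,d\xi=A .$$
From $\int_\Omega|Z-f|^2\ge0$ we obtain
$$\int_\Omega|Z|^2\ge2A-\|f\|_2^2.\tag{6}$$
Combining (4), (5) and (6),
$$b\,Q(\psi)\le\|f\|_2^2-A=\int\frac{R_a-|\alpha_a|^2}{R_a}\,|\hat f|^2\,d\xi .$$
Now use (2) and divide by $b>0$. ∎

If $|\hat f|^2=R_a|\hat u|^2$, the right side of Lemma 1 equals $Q(u)$. We arrange this by factoring $R_a$, using matrices when $d>2$.

## 3. Two families of test spaces

### 3.1. The topological input

Let $m=\lceil d/2\rceil$ and $s=2^{m-1}$, and identify $\mathbb R^{2m}$ with $\mathbb C^m$. Define real-linear matrix-valued maps recursively by
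$$\gamma_1(z)=z,\qquad \gamma_{j+1}(y,z)=\begin{pmatrix}zI&-\gamma_j(y)^*\\ \gamma_j(y)&\bar zI\end{pmatrix}\qquad(y\in\mathbb C^j,\ z\in\mathbb C).\tag{7}$$
Let $\gamma^+=\gamma_m$ and $\gamma^-=\gamma_m\circ\rho$, where the reflection $\rho$ conjugates the first complex coordinate. These are $s\times s$ matrices, and induction gives
$$\gamma^\pm(y)^*\gamma^\pm(y)=|y|^2I_s .\tag{8}$$

We use the following standard form of Bott periodicity [1, 2, 4].

**Bott's theorem.** Every continuous map $G:S^{2m-1}\to GL(N,\mathbb C)$ has an integer degree, its class in the stable group $\pi_{2m-1}(GL(\infty,\mathbb C))\cong\mathbb Z$. The degree is homotopy invariant and vanishes on constant maps. It is additive under pointwise products and direct sums. Precomposition with a self-map of the sphere multiplies it by the Brouwer degree of that map. Finally, $\deg\gamma_m=\pm1$.

In particular $\deg\gamma^-=-\deg\gamma^+$, and so
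$$\deg\bigl((\gamma^-)^{-1}\gamma^+\bigr)=\pm2.\tag{9}$$
For $d=2$ this is elementary. There $s=1$, $\gamma^+(z)=z$, $\gamma^-(z)=\bar z$, and $\deg G$ is the winding number of $\det G$.

### 3.2. Factoring $R_a$

**Lemma 2.** There exist:

* a compact convex set $K\subset\mathbb R^{2m}$ with $0$ in its interior, and a map $\theta:\partial K\to S^{2m-1}$ homotopic to radial projection;
* a continuous map $a:K\to\mathbb C^d$ with $|a|<1$ in the interior of $K$ and $|a|=1$ on $\partial K$;
* maps $a^{(1)},\dots,a^{(s)}$, each identically equal to $a$ or to $\bar a$;
* $s\times s$ matrices $\Gamma_q^\pm(\xi)$, whose entries are affine polynomials in $\xi$ with coefficients continuous in $q\in K$;

with the following properties, where $\mathcal A_q=\operatorname{diag}\bigl(\alpha_{a^{(1)}(q)},\dots,\alpha_{a^{(s)}(q)}\bigr)$.

(i) $\Gamma_q^\pm(\xi)^*\Gamma_q^\pm(\xi)=R_{a(q)}(\xi)I_s$ for $\xi\in\mathbb R^d$.

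(ii) The polynomials in row $i$ of $\Gamma_q^\pm$ vanish at $a^{(i)}(q)$.

(iii) $\Gamma_q^\pm(\xi)=-\mathcal A_q(\xi)\,\gamma^\pm(\theta(q))$ for $q\in\partial K$.

*Proof.* For a real vector $p$ with $|p|\le1$, in any dimension, define
$$\ell_p(\xi)=\bigl((1-|p|^2)I+pp^T\bigr)^{1/2}(\xi-p).$$
This real affine map depends continuously on $p$ and vanishes at $p$. It satisfies
$$|\ell_p(\xi)|^2=R_p(\xi),\qquad\text{and}\qquad \ell_p(\xi)=-\alpha_p(\xi)\,p\ \text{ if }|p|=1.\tag{10}$$

*Even $d$.* Let $K$ be the closed unit ball of $\mathbb R^d$. Take
$$a(q)=a^{(i)}(q)=q,\qquad\theta(q)=q,\qquad\Gamma_q^\pm(\xi)=\gamma^\pm(\ell_q(\xi)).$$
All three properties follow from (8) and (10).

*Odd $d$.* Let
$$K=\{q=(p,w)\in\mathbb R^{d-1}\times\mathbb C:\ |p|\le1,\ |w|\le1\}.$$
With $\sigma=\sqrt{1-|p|^2}$ and $\tau=\sqrt{1-|w|^2}$, put
$$a(q)=(p,\sigma w),\qquad \theta(q)=(\tau p,w).$$
Then $1-|a|^2=1-|\theta|^2=\sigma^2\tau^2$, which vanishes exactly on $\partial K$. On $\partial K$, the real inner product of $\theta(q)$ and $q$ is $\tau|p|^2+|w|^2>0$. Hence $\theta$ is homotopic to radial projection.

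Write $\xi=(\xi',\xi_d)$ and $\beta=1-p\cdot\xi'$, so that $\alpha_a=\beta-\sigma\bar w\xi_d$. For real $\xi$, set
$$y=\tau\,\ell_p(\xi')\in\mathbb R^{d-1},\qquad z=\sigma\xi_d-w\beta\in\mathbb C,\qquad \Gamma_q^\pm(\xi)=\gamma^\pm(y,z).$$
By (2), (10) and direct expansion,
$$|y|^2=\tau^2\bigl(\beta^2+\sigma^2(|\xi'|^2-1)\bigr),\qquad |z|^2-|\alpha_a|^2=\tau^2\bigl(\sigma^2\xi_d^2-\beta^2\bigr).$$
Adding these and using (2) gives $|y|^2+|z|^2=R_a$. This proves (i).

Take $a^{(i)}=a$ for $i\le s/2$ and $a^{(i)}=\bar a$ for $i>s/2$. By (7), the entries in the upper rows are linear combinations of $z$ and the real components of $y$. These polynomials vanish at $a$. The entries in the lower rows are linear combinations of $\sigma\xi_d-\bar w\beta$ and the real components of $y$. These vanish at $\bar a$. This proves (ii).

For (iii) there are two cases. If $|p|=1$, then $\alpha_a=\alpha_{\bar a}=\beta$ is real and $(y,z)=-\beta\,\theta(q)$, so (iii) follows from real linearity of $\gamma^\pm$. If $|w|=1$, then $y=0$, $z=-w\alpha_a$ and $\theta(q)=(0,w)$. Both sides of (iii) then equal $-\operatorname{diag}(w\alpha_aI,\ \bar w\alpha_{\bar a}I)$. ∎

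### 3.3. The test functions

For $q\in K$, define
$$M_q^\pm(\xi)=\frac{\mathcal A_q(\xi)\,\Gamma_q^\pm(\xi)}{R_{a(q)}(\xi)}.$$
The denominator is a nonzero polynomial on $\mathbb R^d$, so $M_q^\pm$ is defined almost everywhere. For $u\in H_0^1(\Omega)^s$ and $c\in\mathbb C^s$, put
$$\Phi_q^\pm(u,c)=\Bigl(\mathcal F^{-1}\bigl(M_q^\pm\hat u\bigr)+\bigl(c_i\,h_{a^{(i)}(q)}\bigr)_{i=1}^s\Bigr)\Big|_\Omega .$$

**Proposition 3.** For fixed $(u,c)$, the map $q\mapsto\Phi_q^\pm(u,c)$ is continuous from $K$ to $L^2(\Omega)^s$. For every $q\in K$, we have $\Phi_q^\pm(u,c)\in H^1(\Omega)^s$ and
$$Q\bigl(\Phi_q^\pm(u,c)\bigr)\le Q(u).\tag{11}$$
For $q\in\partial K$,
$$\Phi_q^+(u,c)=\Phi_q^-\bigl(g(q)u,c\bigr),\qquad g(q):=\gamma^-(\theta(q))^{-1}\gamma^+(\theta(q)).\tag{12}$$

*Proof. Continuity.* By (i) and (3), the operator norm of the multiplier satisfies $\|M_q^\pm\|^2=|\alpha_a|^2/R_a$. By (2), this equals $1+b(1-|\xi|^2)/R_a$. Hence, for every $q\in K$ and a.e. $\xi$,
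$$\|M_q^\pm(\xi)\|\le1+\mathbf 1_{\{|\xi|<1\}}\,|\xi-\operatorname{Re}a(q)|^{-1}.\tag{13}$$

Let $q_n\to q$. Then $M_{q_n}^\pm\to M_q^\pm$ almost everywhere. On $\{|\xi|\ge1\}$, dominated convergence gives $M_{q_n}^\pm\hat u\to M_q^\pm\hat u$ in $L^2$. On $\{|\xi|<1\}$, these functions are bounded in $L^{3/2}$ by (13), because $\hat u$ is bounded and $d\ge2$. They therefore converge in $L^1$ there, by Vitali's theorem.

The inverse Fourier transforms of the two parts converge in $L^2(\mathbb R^d)$ and uniformly, respectively. The exponentials converge uniformly on the bounded set $\Omega$. This proves continuity.

*The inequality.* Let $q$ be an interior point, and put $f=\Gamma_q^\pm(D)u$. By (ii), the component $f_i$ has the form required in Lemma 1 at the point $a^{(i)}(q)$. The function $v+c_ih_{a^{(i)}}$ of that lemma is the $i$th component of $\Phi_q^\pm(u,c)$. Summing over $i$ and using (3), (i) and (1), we obtain
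$$Q\bigl(\Phi_q^\pm(u,c)\bigr)\le\int\frac{|\xi|^2-1}{R_a}\,\bigl|\Gamma_q^\pm\hat u\bigr|^2\,d\xi=Q(u).$$

If $q\in\partial K$, take interior points $q_n\to q$. The functions $\Phi_{q_n}^\pm(u,c)$ converge in $L^2(\Omega)^s$, and by the inequality just proved they are bounded in $H^1(\Omega)^s$. Their limit thus lies in $H^1(\Omega)^s$, and it satisfies (11) by weak lower semicontinuity of the Dirichlet integral.

*The boundary relation.* For $q\in\partial K$, (iii) gives $M_q^+=M_q^-\,g(q)$. The matrix $g(q)$ does not depend on $\xi$, so (12) follows. ∎

## 4. Proof of Theorem A

Suppose that $\lambda_k<\mu_{k+2}$. After dilating $\Omega$, we may assume
$$\lambda_k<1<\mu_{k+2}.$$
Let $E$ be the span of the first $k$ Dirichlet eigenfunctions. Then $Q$ is negative definite on $E$.

Let $W$ be the spectral subspace of the Neumann Laplacian for the interval $[0,1]$. The min–max principle gives $\dim W\le k+1$. The spectral theorem gives
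$$Q(\psi)>0\qquad\text{for all nonzero }\psi\in H^1(\Omega)\text{ orthogonal to }W.\tag{14}$$

Let $\Pi:L^2(\Omega)^s\to W^s$ be the orthogonal projection, and consider the linear maps
$$T_q^\pm=\Pi\,\Phi_q^\pm:\ E^s\oplus\mathbb C^s\longrightarrow W^s .$$
By Proposition 3, they depend continuously on $q\in K$.

Each $T_q^\pm$ is injective. Indeed, suppose that $\psi=\Phi_q^\pm(u,c)$ satisfies $\Pi\psi=0$. By (14) and (11),
$$0\le Q(\psi)\le Q(u)\le0 .$$
Hence $u=0$ and $\psi=0$. The components of $\psi$ are then $c_ih_{a^{(i)}}$, so $c=0$.

The domain of $T_q^\pm$ has dimension $s(k+1)$, and the target has dimension at most $s(k+1)$. So every $T_q^\pm$ is invertible, and
$$G(q)=(T_q^-)^{-1}T_q^+$$
is a continuous map from all of $K$ to $GL(E^s\oplus\mathbb C^s)$. Identify $\partial K$ with $S^{2m-1}$ by radial projection. Since $K$ is contractible, $G|_{\partial K}$ has degree $0$.

On the other hand, write $E^s=\mathbb C^s\otimes E$. By (12),
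$$G(q)=\bigl(g(q)\otimes I_E\bigr)\oplus I_s\qquad(q\in\partial K).$$
This is the direct sum of $k$ copies of $g(q)$ and an identity matrix. By (9), and because $\theta$ is homotopic to radial projection, its degree is $\pm2k\ne0$. This contradiction proves Theorem A. ∎

For $d=2$ the last step is simply this: $\det G$ would be a continuous nowhere vanishing function on the closed unit disk, equal to $q^{2k}$ on the unit circle.

## 5. Proof of Theorem B

Dilate $\Omega$ so that $\lambda_1=1$, and let $\varphi$ be a real first Dirichlet eigenfunction.

**Lemma 4.** For each $\omega\in S^{d-1}$ there is $t\in\mathbb R$ such that both half-spaces $H=\{x\cdot\omega>t\}$ and $H=\{x\cdot\omega<t\}$ satisfy
$$\int_H|\nabla\varphi|^2=\int_H\varphi^2>0.\tag{15}$$

*Proof.* Take $\omega=e_1$ and write $x=(x_1,x')$. Put
$$N(t)=\int\varphi(t,x')^2\,dx',\qquad e(t)=\int\bigl(|\nabla\varphi|^2-\varphi^2\bigr)(t,x')\,dx'.$$
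Both functions are integrable and compactly supported. Test the eigenvalue equation with $\chi(x_1)\varphi$, where $\chi\in C_c^\infty(\mathbb R)$. This gives
$$\int\chi\,e\,dt=-\int\chi'(x_1)\,\varphi\,\partial_1\varphi\,dx=\tfrac12\int\chi''N\,dt .$$
Thus $N''=2e$ in the sense of distributions, and $N$ has a $C^1$ representative.

Let $t$ be a maximum point of $N$. Then $N'(t)=0$, so $\int_{-\infty}^te=\int_t^\infty e=0$. Moreover $N>0$ near $t$. These two facts give (15). ∎

**Lemma 5.** Suppose that $H=\{x\cdot\omega>t\}$ satisfies (15). Then there are $\varepsilon>0$ and $\psi\in H^1(\Omega)$ such that $Q(\psi)<0$ and $\psi=0$ on $\Omega\cap\{x\cdot\omega<t+\varepsilon\}$.

*Proof.* Choose coordinates with $H=\{x_1>0\}$. A tilde denotes the Fourier transform in $x'\in\mathbb R^{d-1}$, with dual variable $\eta$. By (15),
$$B:=\int_H(\partial_1\varphi)^2=\int_0^\infty\!\!\int(1-|\eta|^2)\,|\tilde\varphi|^2\,d\eta\,dx_1 .$$
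For a.e. $x_1$, the function $\tilde\varphi(x_1,\cdot)$ is real analytic, since $\varphi$ has compact support. It is nonzero for a set of $x_1>0$ of positive measure. So the region $|\eta|>1$ makes a strictly negative contribution to the last integral. We can therefore choose $r<1$ such that
$$A:=\int_0^\infty\!\!\int_{|\eta|\le r}(1-|\eta|^2)\,|\tilde\varphi|^2\,d\eta\,dx_1>B .$$

Define real functions $w$ and $v$ by
$$\tilde w=\mathbf 1_{\{x_1>0\}}\mathbf 1_{\{|\eta|\le r\}}\,(1-|\eta|^2)\,\tilde\varphi,\qquad v(x_1,x')=\int_{-\infty}^{x_1}w(y,x')\,dy .$$
For a word $J=(j_1,\dots,j_n)\in\{2,\dots,d\}^n$, write $|J|=n$ and $\partial_J=\partial_{j_1}\cdots\partial_{j_n}$. The empty word is allowed.

Fix a slab $S=(-L,L)\times\mathbb R^{d-1}$ containing $\overline\Omega$. Since $\tilde w$ is supported in $|\eta|\le r$, each $\partial_Jv$ lies in $H^1(S)$. Each also vanishes for $x_1<0$. By Plancherel's theorem,
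$$P_n:=\sum_{|J|=n}\int_\Omega(\partial_Jv)^2\le r^{2n}\|v\|_{L^2(S)}^2 .$$
Separating the $x_1$-derivative from the other derivatives gives
$$\sum_{|J|=n}Q(\partial_Jv)=\sum_{|J|=n}\int_\Omega(\partial_Jw)^2+P_{n+1}-P_n .$$
Sum over $n\ge0$. All the series converge absolutely, and the terms $P_n$ telescope. We get
$$\sum_JQ(\partial_Jv)\le\sum_{n\ge0}\iint|\eta|^{2n}|\tilde w|^2\,d\eta\,dx_1-P_0=A-P_0.\tag{16}$$

On the other hand, integration by parts gives
$$A=\int\varphi\,w=\int\varphi\,\partial_1v=-\int_{\Omega\cap H}v\,\partial_1\varphi\le\sqrt{P_0B}.$$
Since $A>B\ge0$, this forces $P_0>A$. By (16), $Q(\partial_Jv)<0$ for some word $J$.

Translations are continuous in $H^1_{\rm loc}$. So $\psi(x)=(\partial_Jv)(x-\varepsilon e_1)$ has the required properties for small $\varepsilon>0$. ∎

We next choose such functions continuously in $\omega$.

**Lemma 6.** There is an odd map $\omega\mapsto F_\omega\in H^1(\Omega)$ on $S^{d-1}$, continuous in the $L^2$ norm, such that $\int_\Omega F_\omega=0$ and $Q(F_\omega)<0$ for every $\omega$.

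*Proof.* Let $\mathcal U\subset S^{d-1}\times\mathbb R$ be the set of pairs $(\omega,t)$ for which the conclusion of Lemma 5 holds. Since $\Omega$ is bounded, a function $\psi$ that works for one pair works for all nearby pairs. So $\mathcal U$ is open. Also, if $(\omega,t)\in\mathcal U$ and $t'<t$, then $(\omega,t')\in\mathcal U$.

Choose a locally finite continuous partition of unity $(\chi_i)$ on $\mathcal U$, and functions $\psi_i$ such that $\psi_i$ works at every point of the support of $\chi_i$. Put
$$\Psi_{\omega,t}=\Bigl(\sum_i\chi_i(\omega,t)\,\psi_i^2\Bigr)^{1/2}.$$
This is the Euclidean norm of a finite vector of $H^1$ functions. It therefore lies in $H^1(\Omega)$ and satisfies the convexity inequality for gradients (cf. [15, Theorem 7.8]):
$$|\nabla\Psi_{\omega,t}|^2\le\sum_i\chi_i(\omega,t)\,|\nabla\psi_i|^2 .$$
Hence $Q(\Psi_{\omega,t})\le\sum_i\chi_i(\omega,t)\,Q(\psi_i)<0$.

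The function $\Psi_{\omega,t}$ is nonnegative, nonzero, and vanishes on $\{x\cdot\omega\le t\}$. It is $L^2$-continuous in $(\omega,t)$, because $|\sqrt x-\sqrt y|^2\le|x-y|$. Dividing by its integral preserves all these properties, so we may assume $\int_\Omega\Psi_{\omega,t}=1$.

Now let
$$I(\omega)=\{t:\ (\omega,t)\in\mathcal U\ \text{and}\ (-\omega,-t)\in\mathcal U\}.$$
This set is an interval, and it is nonempty by Lemmas 4 and 5. We have $I(-\omega)=-I(\omega)$. Each $t\in I(\omega)$ also belongs to $I(\omega')$ for all $\omega'$ near $\omega$. A partition of unity on the sphere therefore gives a continuous function $t_0$ with $t_0(\omega)\in I(\omega)$. The function
$$t(\omega)=\tfrac12\bigl(t_0(\omega)-t_0(-\omega)\bigr)$$
is continuous and odd, and it still satisfies $t(\omega)\in I(\omega)$.

Define
$$F_\omega=\Psi_{\omega,t(\omega)}-\Psi_{-\omega,-t(\omega)} .$$
This map is odd and $L^2$-continuous, and $\int_\Omega F_\omega=0$. The two terms are supported on opposite sides of a hyperplane, so their energies add. Thus $Q(F_\omega)<0$. ∎

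*Proof of Theorem B.* Suppose that $\mu_{d+1}\ge1$. Let $W$ be the real spectral subspace of the Neumann Laplacian for $[0,1)$. By the min–max principle, $\dim W\le d$. The space $W$ contains the constants, so their orthogonal complement $W_0$ in $W$ has dimension at most $d-1$.

The orthogonal projection of $F_\omega$ onto $W_0$ is a continuous odd map $S^{d-1}\to W_0$. By the Borsuk–Ulam theorem, it vanishes at some $\omega$. Since $F_\omega$ has mean zero, it is then orthogonal to all of $W$. The spectral theorem gives $Q(F_\omega)\ge0$, contradicting Lemma 6. Hence $\mu_{d+1}<1=\lambda_1$. ∎

## References

1. M. F. Atiyah, *Algebraic topology and elliptic operators*, Comm. Pure Appl. Math. 20 (1967), 237–249.
2. M. F. Atiyah, R. Bott, A. Shapiro, *Clifford modules*, Topology 3, suppl. 1 (1964), 3–38.
3. R. Benguria, M. Levitin, L. Parnovski, *Fourier transform, null variety, and Laplacian's eigenvalues*, J. Funct. Anal. 257 (2009), 2088–2123.
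4. R. Bott, *The stable homotopy of the classical groups*, Ann. of Math. 70 (1959), 313–337.
5. G. Cox, S. MacLachlan, L. Steeves, *Isoperimetric relations between Dirichlet and Neumann eigenvalues*, arXiv:1906.10061.
6. N. Filonov, *On an inequality between Dirichlet and Neumann eigenvalues for the Laplace operator*, Algebra i Analiz 16 (2004), 172–176.
7. N. Filonov, *Inequalities between Dirichlet and Neumann eigenvalues in large dimensions*, arXiv:2606.30120.
8. N. Filonov, *On the inequality $\mu_3<\lambda_1$ for the eigenvalues of the Laplace operator*, arXiv:2610.13180.
9. P. Freitas, M. Gama, *On the (growing) gap between Dirichlet and Neumann eigenvalues*, arXiv:2405.18079.
10. L. Friedlander, *Some inequalities between Dirichlet and Neumann eigenvalues*, Arch. Rational Mech. Anal. 116 (1991), 153–160.
11. M. Fries, M. Goffeng, G. Miranda, *Friedlander's inequality and the de Rham complex*, arXiv:2412.03369.
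12. L. Hatcher, *Hot spots in domains of constant curvature*, arXiv preprint, August 2025.
13. J. Hersch, *Quatre propriétés isopérimétriques de membranes sphériques homogènes*, C. R. Acad. Sci. Paris Sér. A 270 (1970), 1645–1648.
14. B. Hua, F. Münch, H. Zhang, *Inequalities between Dirichlet and Neumann eigenvalues on surfaces*, arXiv:2412.19480.
15. E. H. Lieb, M. Loss, *Analysis*, 2nd ed., American Mathematical Society, 2001.
16. H. A. Levine, H. F. Weinberger, *Inequalities between Dirichlet and Neumann eigenvalues*, Arch. Rational Mech. Anal. 94 (1986), 193–208.
17. M. Levitin, D. Mangoubi, I. Polterovich, *Topics in Spectral Geometry*, American Mathematical Society, 2023.
18. V. Lotoreichik, J. Rohleder, *Eigenvalue inequalities for the Laplacian with mixed boundary conditions*, J. Differential Equations 263 (2017), 491–508.
19. L. E. Payne, *Inequalities for eigenvalues of membranes and plates*, J. Rational Mech. Anal. 4 (1955), 517–529.
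20. J. Rohleder, *Inequalities between Neumann and Dirichlet Laplacian eigenvalues on planar domains*, arXiv:2306.12922.
21. J. Rohleder, *A strict Neumann–Dirichlet eigenvalue inequality on planar domains*, arXiv:2611.31134.
22. Q. Tang, H. Zhang, *Neumann–Dirichlet eigenvalue comparison at the first Dirichlet threshold in the plane*, arXiv:2609.05893.
23. H. F. Weinberger, *An isoperimetric inequality for the $N$-dimensional free membrane problem*, J. Rational Mech. Anal. 5 (1956), 633–636.
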